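\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem*{Thm-A}{Theorem A}
\newtheorem*{Thm-B}{Theorem B}
\newtheorem*{Thm-C}{Theorem C}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\lcm}{lcm}
\newcommand{\XX}{\mathbb{X}}\newcommand{\LL}{\mathbb{L}}
\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\Se}{\mathbb{S}}
\newcommand{\Tt}{\mathcal{T}}\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Cc}{\mathcal{C}}\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Zz}{\mathcal{Z}}\newcommand{\mm}{\mathfrak{m}}
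\newcommand{\vx}{\vec{x}}\newcommand{\vy}{\vec{y}}
\newcommand{\vc}{\vec{c}}\newcommand{\vu}{\vec{u}}
\newcommand{\svect}{\underline{\mathrm{vect}}\textrm{-}}
\newcommand{\coh}{\mathrm{coh}\textrm{-}}
\newcommand{\Der}{\mathrm{D}^b}
\newcommand{\define}[1]{\emph{#1}}

\begin{document}

\title[Triangle singularities and mapping class groups]{Triangle singularities, mapping class groups, and Grassmannian cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the automorphism group of the singularity category of $x^a+y^b+z^c$ whenever one weight equals $2$ or is coprime to the two others. Modulo Serre functor and suspension it is the mapping class group of an orbifold sphere. For all weight triples of negative Euler characteristic we decide whether the group is generated by the suspension and the automorphisms of coherent sheaves, answering a question of Kussin, Lenzing and Meltzer. As an application we compute the cluster modular group of $\Gr(a,a+b)$ for all $a,b\geq3$. It is generated by the braid symmetries, the cyclic shift, the twist and, for $a=b$, one involution, as conjectured by Fraser.
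\end{abstract}

\maketitle

\section{Introduction and main results}

Let $k$ be an algebraically closed field and $\XX$ the weighted projective line of type $(a,b,c)$. Kussin, Lenzing and Meltzer \cite{KLM} identified the stable category of vector bundles $\svect\XX$, which is the graded singularity category of $x^a+y^b+z^c$, with the derived category of a cuboid. For Euler characteristic $\chi_\XX\geq0$ its automorphism group is known through \cite{MY} and \cite{LM}. For $\chi_\XX<0$ the category is wild and not piecewise hereditary, and \cite[Section~9.3]{KLM} asks whether the group is generated by $\Aut(\coh\XX)$ and the suspension. We answer this question for all weights, and compute the group for a large class of them.

It is convenient to allow any number of variables. Let $\Tt(p_1,\dots,p_n)$ be the graded singularity category of $x_1^{p_1}+\dots+x_n^{p_n}$, so that $\svect\XX=\Tt(a,b,c)$. Weights equal to $2$ may be omitted without changing the category. By $\Aut\Tt$ we mean the group of isomorphism classes of $k$-linear exact self-equivalences, and by $\Zz$ its subgroup generated by the Serre functor and the suspension.

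For $a,b\geq3$ put $d=\gcd(a,b)$. Let $O=O_{a,b}$ be the sphere with $d$ punctures and two cone points of orders $a/d$ and $b/d$, where a cone point of order one is an ordinary point. Its \define{mapping class group} $\Mod(O)$ consists of the isotopy classes of orientation preserving homeomorphisms which permute the punctures and fix the cone points.

\begin{Thm-A}
Let $n\geq2$ and $p_1,\dots,p_n\geq3$. Assume that $p_i$ and $p_j$ are coprime for all $i<j$ with $(i,j)\neq(1,2)$, and put $(a,b)=(p_1,p_2)$. Then there is a central extension
$$1\to\Zz\to\Aut\Tt(p_1,\dots,p_n)\to\Mod(O_{a,b})\to1 .$$
\end{Thm-A}

This covers all types $(2,a,b)$ with $a,b\geq 3$, that is, the derived Picard groups of the commutative rectangles. It also covers the triples in which one weight is coprime to the other two. For $a\leq b$ the quotient is as follows.
\begin{center}
\begin{tabular}{|l|l|}\hline
weights & $\Mod(O_{a,b})$\\\hline
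$d=1$ & trivial\\
$1<d<a$ & Artin group of type $B_d$ modulo its center\\
$d=a<b$ & braid group on $d$ strands modulo its center\\
$d=a=b$ & mapping class group of the $d$-punctured sphere\\\hline
\end{tabular}
\end{center}
The Dynkin and tubular cases $(3,3)$, $(3,4)$, $(3,5)$, $(3,6)$, $(4,4)$ agree with \cite{MY,LM}.

\begin{Thm-B}
For a weight triple with $\chi_\XX<0$ the following are equivalent.
\begin{enumerate}
\item[(i)] $\Aut(\svect\XX)$ is generated by $\Aut(\coh\XX)$ and the suspension.
\item[(ii)] $\Aut(\svect\XX)$ has no free subgroup of rank two.
\item[(iii)] Any two weights larger than $2$ are coprime or both equal to $3$.
\end{enumerate}
\end{Thm-B}

A second question from \cite[Section~9.5]{KLM} gets a negative answer: exceptional objects are not determined, up to suspension, by their classes in the Grothendieck group. This happens already for type $(2,3,9)$, see Corollary~\ref{cor:K0}. Two other questions from that paper were settled by Dong and Ruan \cite{DR}.

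Our main application concerns the cluster algebra of the Grassmannian $\Gr(a,a+b)$. Fraser \cite{Fraser} found an action of the extended affine braid group on $d$ strands by cluster symmetries. He conjectured that, together with the previously known symmetries, it generates the cluster modular group, and he proved this for $\Gr(3,9)$ and $\Gr(4,8)$.

\begin{Thm-C}
For $a,b\geq3$ the cluster modular group $\Gg$ of $\Gr(a,a+b)$ is a central extension
$$1\to\ZZ\big/\tfrac{2(a+b)}{d}\ZZ\to\Gg\to\Mod(O_{a,b})\to1 .$$
The kernel is generated by the twist, that is, by the suspension of the cluster category. The group $\Gg$ is generated by Fraser's braid symmetries, the cyclic shift, the twist and, for $a=b$, the transposition of the rectangular seed.
\end{Thm-C}

The difficulty in Theorem~A is to control an arbitrary automorphism $\Phi$. Our starting point is that $\Phi$ commutes with the Serre functor. Therefore the image of the residue field is annihilated by $x_1x_2$ and by $x_3,\dots,x_n$. Such an object can be recovered from its restriction to the zero locus of these elements. That locus is governed by a gentle algebra, whose surface is the Milnor fibre of $x^a+y^b$. The images of the twisted residue fields thus become curves, and their intersection numbers force them to describe a polygon in $O$.

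Several ingredients come from earlier work. The functors which realize the half twists are base changes of spherical twists \cite{ST,IR}; Fraser and Keller \cite{FK} used the same bimodules to categorify Fraser's action. The study of such actions through curves goes back to Khovanov and Seidel \cite{KS}, and the closest model for a generation theorem is the work of Ishii and Uehara \cite{IU} on $A_n$-resolutions. Restriction to an anticanonical divisor is a basic tool in \cite{Pir}. The appearance of the Milnor fibre is an instance of mirror symmetry \cite{LU,Hab}, which we do not use. We do use the surface model of gentle algebras \cite{HKK,OPS,Opper}.

Section~\ref{sect:basics} collects properties of the residue field, and Section~\ref{sect:coprime} removes coprime weights. Sections~\ref{sect:curves} and~\ref{sect:twists} translate objects into curves and twists into homeomorphisms. Theorems~A and~B are proved in Section~\ref{sect:aut}, and Theorem~C in Section~\ref{sect:cluster}. Section~\ref{sect:comments} says what remains open.

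\section{Definitions and basic properties}\label{sect:basics}

Let $p_1,\dots,p_n\geq2$. The abelian group $\LL$ has generators $\vx_1,\dots,\vx_n$ and relations $p_1\vx_1=\dots=p_n\vx_n=:\vc$. It grades the algebra $S=k[x_1,\dots,x_n]/(\sum x_i^{p_i})$. The category $\Tt=\Tt(p_1,\dots,p_n)$ is the bounded derived category of finitely generated $\LL$-graded $S$-modules modulo the perfect complexes. We write $M(v)$ for the twist by $v\in\LL$, and $k$ for the residue field. For $n=3$ the objects $k(v)$ are, up to suspension, the Auslander bundles of \cite{KLM}. We put
$$\vx_I=\sum_{i\in I}\vx_i,\qquad h(M,N)=\sum_{j\in\ZZ}\dim\Hom(M,N[j]).$$
The next statement is known, see \cite{KLM,FU,HIMO}.

\begin{proposition}\label{prop:known}
\begin{enumerate}
\item[(i)] $\Tt$ is equivalent to the bounded derived category of the incidence algebra $\Sigma$ of $\prod_i[1,p_i-1]$. Each simple $\Sigma$-module corresponds to a shift of some $k(v)$.
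\item[(ii)] We have $[2]=(\vc)$, and the Serre functor is $\Se=(-\vx_1-\dots-\vx_n)[n]$.
\item[(iii)] For $I\subset\{1,\dots,n\}$ the space $\Hom^*(k(v),k(v-\vx_I))$ is one-dimensional and lies in degree $|I|$. If $v-w$ is not congruent to any $\vx_I$ modulo $\ZZ\vc$, then $h(k(v),k(w))=0$.
\end{enumerate}
\end{proposition}

Let $H\subset\LL$ be the subgroup generated by $\vc$ and $\vx_1+\dots+\vx_n$. Every $\Phi\in\Aut\Tt$ commutes with $\Se$ and $[1]$, hence
\begin{equation}\label{eq:commute}
\Phi(M(w))\cong(\Phi M)(w)\qquad\text{for }w\in H .
\end{equation}

\begin{lemma}\label{lem:rigid}
If $\Phi k(v)$ is a shift of $k(v)$ for every $v\in\LL$, then $\Phi$ is a power of the suspension.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:known}(iii) the shifts for $v$ and $v-\vx_i$ agree. So we may assume that $\Phi$ fixes all $k(v)$, hence all simple $\Sigma$-modules. The algebra $\Sigma$ is triangular, so $\Phi$ is given by a two-sided tilting complex \cite{Chen16}. Since $\Phi$ fixes the simple modules, it comes from an automorphism of $\Sigma$ fixing the primitive idempotents. Such an automorphism is inner, because the poset has a least element.
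\end{proof}

In particular, $\Zz$ is central and consists of the functors $(w)[j]$ with $w\in H$.

\section{Removing coprime weights}\label{sect:coprime}

Fix $1\leq r\leq n$. We denote by $\LL_r\subset\LL$, $S_r=S/(x_{r+1},\dots,x_n)$ and $\Tt_r$ the objects attached to $(p_1,\dots,p_r)$. Restriction of scalars gives a functor $\iota:\Tt_r\to\Tt$. In this section $I$ and $I'$ are subsets of $\{r+1,\dots,n\}$.

\begin{lemma}\label{lem:iota}
\begin{enumerate}
\item[(i)] The functor $\iota$ is fully faithful. If $h(\iota N,(\iota N')(-w))\neq0$, then $w\equiv\vx_I$ modulo $\LL_r$ for some $I$.
\item[(ii)] Let $M\in\Tt$ be indecomposable with $\Hom(M,M(\vx_i))=0$ for all $i>r$. Then $M\cong(\iota N)(w)$ for some $N\in\Tt_r$ and $w\in\LL$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $\LL$-graded singularity category of $S_r$ is a product of copies of $\Tt_r$, indexed by $\LL/\LL_r=\prod_{i>r}\ZZ/p_i$. The sequence $x_{r+1},\dots,x_n$ is $S$-regular. Hence restriction of scalars and its left adjoint $\iota^*=-\otimes^{\mathrm L}_SS_r$ preserve perfect complexes, and the adjunction passes to singularity categories. The object $\iota^*\iota N$ is filtered by the objects $N(-\vx_I)[|I|]$. These lie in distinct factors of the product, so $\iota^*\iota N$ is their direct sum. This proves (i).

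The restriction of $\iota^*M$ to $S$ is the iterated cone of the natural transformations $x_{r+1},\dots,x_n$ on $M$. They vanish on $M$, hence on sums of twists and shifts of $M$. So $M$ is a direct summand of the iterated cone. Now (ii) follows from (i) and the Krull--Schmidt property.
\end{proof}

From now on all weights are at least $3$, unless stated otherwise. Then $h(k(v),k(v+\vx_i))=0$ by Proposition~\ref{prop:known}(iii). Further, if $p_i$ is coprime to all other weights, then $\vx_i\in H$ by the Chinese remainder theorem.

\begin{proposition}\label{prop:reduction}
Assume $\vx_i\in H$ for all $i>r$, and let $G_r\subset\Aut\Tt$ be the stabilizer of the subcategory $\iota\Tt_r$. Then $\Aut\Tt=\Zz\, G_r$, the restriction $G_r\to\Aut\Tt_r$ is injective, and $\Zz\cap G_r$ consists of the functors $(w)[j]$ with $w\in H\cap\LL_r$.
\end{proposition}
\begin{proof}
We first make an observation. Suppose $M\in(\iota\Tt_r)(w)$ and $M'\in(\iota\Tt_r)(w')$ satisfy $h(M,M'(-\vx_I))\neq0$ for all $I$. By Lemma~\ref{lem:iota}(i), each $w-w'+\vx_I$ is congruent to some $\vx_{I'}$. So each coordinate $e\in\ZZ/p_i$ of $w-w'$ has $e,e+1\in\{0,1\}$. As $p_i\geq3$, we get $w\equiv w'$ modulo $\LL_r$. Taking $M=M'=k(v)$ shows that $k(v)\in\iota\Tt_r$ only for $v\in\LL_r$, which gives the last assertion.

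Let $\Phi\in\Aut\Tt$. By \eqref{eq:commute} and Lemma~\ref{lem:iota}(ii), each $\Phi k(v)$ lies in some $(\iota\Tt_r)(w_v)$. The observation applies to $\Phi k(v)$ and $\Phi k(v-\vx_i)$ for $i\leq r$. Hence the coset of $w_v$ is constant for $v\in\LL_r$. Since $\LL=\LL_r+H$, we may multiply $\Phi$ by an element of $\Zz$ and obtain $\Phi(\iota\Tt_r)\subset\iota\Tt_r$. In the same way $\Phi^{-1}$ maps $\iota\Tt_r$ into some $(\iota\Tt_r)(w)$. This subcategory then contains $k$, so $w\in\LL_r$. Thus $\Phi\in G_r$.

If $\Phi\in G_r$ restricts to the identity, it fixes $k(v)$ for all $v\in\LL_r+H=\LL$. So it is trivial by Lemma~\ref{lem:rigid}.
\end{proof}

\begin{corollary}\label{cor:coprime}
For pairwise coprime weights, $\Aut\Tt=\Zz$.
\end{corollary}
\begin{proof}
Here $H=\LL$. Lemma~\ref{lem:iota} with $r=1$ shows that $\Phi k$ is a twist of $\iota N$, where $N=k[x_1]/(x_1^j)$ and $\Hom(N,N(\vx_1))=0$. This forces $j=1$ or $j=p_1-1$. In both cases $\Phi k\cong k(w)[l]$ for some $w$ and $l$. Now use \eqref{eq:commute} and Lemma~\ref{lem:rigid}.
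\end{proof}

\section{Objects and curves}\label{sect:curves}

In this section and the next, $\Tt=\Tt(a,b)$ with $a,b\geq3$ and $d=\gcd(a,b)\geq2$. We write
$$P=k[x,y],\quad f=x^a+y^b,\quad S=P/(f),\quad u=xy,\quad \vu=\vx+\vy .$$
Thus $\Se=(-\vu)[2]$. Put $\Gamma=\LL/\ZZ\vc=\ZZ/a\times\ZZ/b$. Its subgroup $C=H/\ZZ\vc$ is cyclic of order $m=\lcm(a,b)$, generated by $\vu$. We identify $\LL/H$ with $\ZZ/d$ by $\vx\mapsto1$, $\vy\mapsto-1$, and call the image of $v$ its \define{class}.

\subsection{The surface}
For each coset of $\ZZ\vx$ in $\Gamma$ take a regular ideal hyperbolic $a$-gon, called an \define{$x$-polygon}. Label its sides counterclockwise by the elements $v,v+\vx,v+2\vx,\dots$ of the coset. Define $y$-polygons likewise. Gluing equally labelled sides, midpoint to midpoint, yields an oriented complete hyperbolic surface $F$ with ideal arcs $\beta_v$, $v\in\Gamma$. The dual ribbon graph $K$ is complete bipartite, with edge set $\Gamma$.

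The group $\Gamma$ acts on $F$ by isometries. Only the centers of the polygons have nontrivial stabilizers, namely $\ZZ\vx$ and $\ZZ\vy$. In particular, \emph{$\vu$ has no fixed point in $F$}. Going clockwise around a puncture one meets the arcs in the order
\begin{equation}\label{eq:order}
\dots,\ \beta_v,\ \beta_{v+\vx},\ \beta_{v+\vu},\ \beta_{v+\vu+\vx},\ \dots
\end{equation}
So there are $d$ punctures, each fixed by $C$.

The quotient $F/C$ is the orbifold $O$. It is glued from two $d$-gons, whose centers are the cone points. Their common sides are arcs $a_j$, $j\in\ZZ/d$, where $a_j$ is the image of the $\beta_v$ of class $j$. For the covering $F\to O$, small counterclockwise loops have monodromy
\begin{equation}\label{eq:monodromy}
-\vu\ \text{ at each puncture},\qquad d\vx\ \text{ and }\ d\vy\ \text{ at the cone points}.
\end{equation}

By an \define{arc in $O$} we mean a simple arc which joins two distinct punctures and avoids the cone points. Isotopies avoid the cone points too. The \define{figure eight} of an arc is the closed curve with one double point whose two lobes are thin discs around the two halves of the arc. By \eqref{eq:order}, the lifts of the figure eight of $a_j$ are the curves $\alpha_v$ of class $j$, where $\alpha_v$ is the $4$-cycle of $K$ with edges $v$, $v-\vx$, $v-\vu$, $v-\vy$.

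A mapping class of $F$ which fixes every $\beta_v$ is trivial. Indeed, it fixes each polygon together with all its sides.

\subsection{The gentle algebra}
The algebra $\Lambda=S/(u)$ is graded Frobenius with socle in degree $\vc$. Let $\Dd$ be its $\LL$-graded stable module category. The Auslander--Reiten translation of $\Dd$ is $\tau=(\vc)[-2]$.

Let $\delta:\LL\to\ZZ$ be the homomorphism with $\delta(\vc)=m$. The set $W=\{v\mid0\leq\delta(v)<m\}$ maps bijectively to $\Gamma$. The graded $\Lambda$-modules with composition factors $k(v)$, $v\in W$, are the modules over a triangular gentle algebra $A$. It has vertex set $W$, arrows $x:v\to v-\vx$ and $y:v\to v-\vy$, and relations $xy=yx=0$. The graded $\Lambda$-modules are the modules over the repetitive algebra of $A$ \cite{Chen09}. So Happel's theorem \cite{Happel} gives an equivalence $\Dd\simeq\Der(A)$ which is the identity on $A$-modules.

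The maximal nonzero paths of $A$ correspond to the cosets of $\ZZ\vx$ and $\ZZ\vy$ in $\Gamma$. Hence the ribbon graph of $A$ is $K$. Its marked surface has interior $F$ and carries $a+b$ marked points on the boundary. We use the following facts. Parts (a)--(d) are in \cite{HKK,OPS}, see also \cite{BCS} for (c), and part (e) is due to Opper \cite{Opper}.

\begin{theorem}\label{thm:gentle}
\begin{enumerate}
\item[(a)] The indecomposables of $\Dd$ are \define{strings}, given by graded arcs between marked points, and \define{bands}, given by graded primitive closed curves with an indecomposable local system. Shifting changes only the grading. We write $\kappa(X)$ for the homotopy class in $F$ of the curve of $X$, so that arcs end in punctures.
\item[(b)] The functor $\tau$ fixes each band and moves both ends of a string to the next marked point.
\item[(c)] For a string module $X$ over $A$ with successive vertices $v_1,\dots,v_r$, the arc $\kappa(X)$ crosses the edges $v_1,\dots,v_r$ of $K$ in turn.
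\item[(d)] A band $X$ of rank $r$ on a curve with $s$ self-intersections has $h(X,X)=2r+2r^2s$. If $X$ is a band of rank one, $Y$ is a string or a band of rank one, and $\kappa(X)\neq\kappa(Y)$, then $h(X,Y)$ is the geometric intersection number $i(\kappa(X),\kappa(Y))$. Two non-isomorphic bands of rank one on the same graded simple curve have the same class in $\mathrm K_0(\Dd)$, and $h$ vanishes between them.
\item[(e)] Each $\Psi\in\Aut\Dd$ acts on the curves of indecomposables by an orientation preserving homeomorphism of the marked surface.
\end{enumerate}
\end{theorem}

By (c) we have $\kappa(k(v))=\beta_v$ for $v\in W$. By (b) this holds for all $v\in\LL$. So by (e) \emph{the twist $(w)$ acts on curves as the isometry $w\in\Gamma$}. In particular the twists permute the boundary components transitively. Each component therefore has $(a+b)/d\geq2$ marked points, and \emph{no string is fixed by $\tau$}.

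\subsection{Small objects}
Let $\partial=-\otimes^{\mathrm L}_S\Lambda:\Tt\to\Dd$, with right adjoint $\rho$ given by restriction of scalars. Then $\rho\partial M$ is the cone of $u:M(-\vu)\to M$.

\begin{definition}
An object $M\in\Tt$ is \define{small} if it is exceptional and $\Hom(M,M(\vu))=0$.
\end{definition}

Each $k(v)$ is small. By \eqref{eq:commute} every automorphism preserves smallness.

\begin{proposition}\label{prop:small}
Let $M$ and $M'$ be small.
\begin{enumerate}
\item[(i)] $\partial M$ is a band of rank one on a simple closed curve $\gamma(M)$.
\item[(ii)] If $\gamma(M)=\gamma(M')$, then $M'$ is a shift of $M$. Otherwise
$$i(\gamma(M),\gamma(M'))=h(M,M')+h(M',M).$$
\item[(iii)] $\gamma(k(v))=\alpha_v$.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $u$ vanishes on $M$, we have
\begin{equation}\label{eq:split}
\rho\partial M\cong M\oplus M(-\vu)[1]=M\oplus\Se M[-1].
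\end{equation}
By adjunction and Serre duality, $h(\partial M',\partial M)=h(M',M)+h(M,M')$, and $\Hom^*(\partial M,\partial M)=k\oplus k[-1]$. So $\partial M$ is indecomposable. It is fixed by $\tau$ because $M(\vc)\cong M[2]$, hence it is a band. Theorem~\ref{thm:gentle}(d) now gives (i) and the formula in (ii).

Assume $\gamma(M)=\gamma(M')$, and shift $M'$ so that the gradings of the curves agree. Then $\partial M$ and $\partial M'$ have the same class. For the Euler forms we have $\chi(M,k(v))=\chi(\partial M,k(v))$, and the $k(v)$ generate $\Tt$. Hence $\chi(M,-)=\chi(M',-)$, and so $\chi(M,M')=1$. Thus $h(\partial M,\partial M')\neq0$, which implies $\partial M\cong\partial M'$. By \eqref{eq:split}, $M'$ is $M$ or $\Se M[-1]$. The second case is excluded since $\chi(M,\Se M[-1])=-1$.

Finally, $i(\gamma(k(v)),\beta_w)=h(\partial k(v),k(w))$, which by adjunction equals $h(k(v),k(w))$ computed in $\Tt$. This number is one for $w\in\{v,v-\vx,v-\vy,v-\vu\}\subset\Gamma$ and zero otherwise. This proves (iii).
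\end{proof}

\section{Twist functors and half twists}\label{sect:twists}

The $\LL$-graded $P$-modules are the $H$-graded modules over the preprojective algebra $\Pi$ of type $\tilde A_{d-1}$, whose vertices are the classes. For $j\in\ZZ/d$ the ideal $I_j=\Pi(1-e_j)\Pi$ is a two-sided tilting module \cite{IR,BIRS}. The functor $-\otimes^{\mathrm L}_\Pi I_j$ sends $P(w)$ to $\mm(w)$, where $\mm=(x,y)$, if $w$ has class $j$. It fixes the other $P(w)$.

The algebra $\Pi$ is free over its central graded subalgebra $R=k[f,u]$, and $I_j$ is an invertible bimodule over $R$. Derived base change along $R\to R'$ preserves invertibility \cite{Rickard}. The resulting self-equivalences preserve perfect complexes, commute with twists by $H$, and are compatible with extension and restriction of scalars. For $R'=R/(f)$ and $R'=R/(f,u)$ we get automorphisms of $\Tt$ and of $\Dd$. We denote both by $T_j$, and have $\partial T_j\cong T_j\partial$. The choice $R'=R[x_3,\dots,x_n]/(f+\sum_{i\geq3}x_i^{p_i})$ shows:
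\begin{equation}\label{eq:extend}
\text{$T_j$ extends along $\iota$ to $\Tt(a,b,p_3,\dots,p_n)$, for any $p_3,\dots,p_n\geq2$.}
\end{equation}

We apply $I_j$ to the Koszul resolution $P(v-\vu)\to P(v-\vx)\oplus P(v-\vy)\to P(v)$ of $k(v)$. In both $\Tt$ and $\Dd$ this gives
\begin{equation}\label{eq:Tk}
T_jk(v)=\begin{cases}k(v-\vu)[1]&\text{if $v$ has class $j$,}\\ \big(P/(x^s,xy,y^t)\big)(v)&\text{otherwise.}\end{cases}
\end{equation}
Here $s=2$ if $v-\vx$ has class $j$, and $s=1$ if not. The exponent $t$ depends on $v-\vy$ in the same way.

\begin{definition}
Let $\varphi$ be an orientation preserving homeomorphism of $F$ commuting with $C$. We say that $\varphi$ \define{represents} $\Phi\in\Aut\Tt$ if $\gamma(\Phi M)=\varphi(\gamma(M))$ for all small $M$.
\end{definition}

Representatives can be composed and inverted, and they descend to $O$. The suspension is represented by the identity, and the twist $(w)$ by $w\in\Gamma$. For $a=b$ the \define{transposition} $x\leftrightarrow y$ acts on $\Tt$ and $\Dd$. By Theorem~\ref{thm:gentle}(e) it is represented by the isometry exchanging $x$-polygons and $y$-polygons. We call an automorphism \define{standard} if it is a product of functors of these three kinds.

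\begin{proposition}\label{prop:half}
The functor $T_j$ is represented by a lift of a half twist $\sigma_j$ along $a_j$.
\end{proposition}
\begin{proof}
Choose the direction of $\sigma_j$ such that $\sigma_j(a_{j+1})$ passes the common end of $a_j$ and $a_{j+1}$ inside the image of the $x$-polygons. At the other end of $a_j$, the arc $\sigma_j(a_{j-1})$ then passes inside the image of the $y$-polygons. By \eqref{eq:monodromy} the half twist preserves the monodromy of $F\to O$. So it has a lift $\varphi$ which commutes with $C$ and is the identity away from the lifts of $a_j$.

Suppose $v$ is not of class $j$. If $v-\vx$ has class $j$, then $\varphi$ prolongs one end of $\beta_v$ along $\beta_{v-\vx}$, cutting off a corner of an $x$-polygon. If $v-\vy$ has class $j$, it prolongs the other end along $\beta_{v-\vy}$, cutting off a corner of a $y$-polygon. Nothing else changes. A twist of the module $T_jk(v)$ is an $A$-module, so \eqref{eq:Tk} and Theorem~\ref{thm:gentle}(c) give $\varphi(\beta_v)=\kappa(T_jk(v))$.

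Suppose $v$ has class $j$. In the clockwise order \eqref{eq:order}, $\beta_v$ is the last lift of $a_j$ before an end of $\beta_{v+\vx}$. The image of this end lies between $\beta_{v-\vx}$ and $\beta_v$. The last lift of $a_j$ before it is $\beta_{v-\vu}$. Hence $\varphi(\beta_v)=\beta_{v-\vu}=\kappa(T_jk(v))$.

So $\varphi$ agrees on all $\beta_v$ with the homeomorphism which Theorem~\ref{thm:gentle}(e) attaches to $T_j\in\Aut\Dd$. The two are therefore isotopic, and $\partial T_j\cong T_j\partial$ gives the claim.
\end{proof}

Let $G\subset\Aut\Tt$ be generated by the $T_j$ and the standard automorphisms. The half twists $\sigma_j$ and the rotation induced by $\vx\in\Gamma$ generate $\Mod(O)$, since this group is a quotient of the annular braid group \cite{KP}. Hence \emph{every element of $G$ has a representative, and every element of $\Mod(O)$ is induced by one of these}.

\section{The automorphism group}\label{sect:aut}

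\subsection{Two variables}
We keep the assumptions of Section~\ref{sect:curves}. The first lemma also holds for $d=1$.

\begin{lemma}\label{lem:standard}
If each $\Phi k(v)$ is a shift of some $k(w)$, then $\Phi$ is standard.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:known}(iii), the objects $k(v)$ up to shift are parametrized by $\Gamma$. The induced permutation $\pi$ of $\Gamma$ commutes with translation by $\vu$. It maps the pair $\{v-\vx,v-\vy\}$ to $\{\pi(v)-\vx,\pi(v)-\vy\}$, either in this order or in the reverse one. Since $\pi(v-\vu)=\pi(v)-\vu$, the same alternative holds at $v$, $v-\vx$ and $v-\vy$, hence everywhere. In the first case $\pi$ is a translation. In the second case $a=b$, and $\pi$ is a translation composed with the transposition. Now apply Lemma~\ref{lem:rigid}.
\end{proof}

\begin{theorem}\label{thm:generation}
We have $\Aut\Tt=G$.
\end{theorem}
\begin{proof}
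Let $\Phi\in\Aut\Tt$ and $\gamma_v=\gamma(\Phi k(v))$ for $v\in\Gamma$. Put $\mathcal N=\{\pm\vx,\pm\vy,\pm\vu\}$, a set of six elements of $\Gamma$. By Propositions~\ref{prop:known}(iii) and~\ref{prop:small} the $\gamma_v$ are distinct simple closed curves with
\begin{equation}\label{eq:pattern}
i(\gamma_v,\gamma_w)=1\ \text{ if }w-v\in\mathcal N,\qquad i(\gamma_v,\gamma_w)=0\ \text{ otherwise}.
\end{equation}
In particular they are not peripheral, and we take them to be geodesics. By \eqref{eq:commute}, each $w\in C$ maps $\gamma_v$ to $\gamma_{v+w}$. So the curves of class $j$ have a common image $\bar\gamma_j$ in $O$.

\underline{Step 1.} \emph{Each $\bar\gamma_j$ is the figure eight of an arc $b_j$.} If $0\neq w\in C$ maps a point of $\gamma_v$ into $\gamma_v$, then $w=\pm\vu$ by \eqref{eq:pattern}. Since $\vu$ has no fixed point, $\bar\gamma_j$ avoids the cone points. Moreover, the projection identifies exactly two points of $\gamma_v$, and these differ by $\vu$. So $\bar\gamma_j$ has one transverse double point, which splits it into two simple loops of monodromy $\pm\vu$.

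Consider one of these loops. One of the two discs bounded by it has boundary monodromy $-\vu$. Suppose this disc contains $e$ punctures, and let $\varepsilon,\varepsilon'\in\{0,1\}$ record which of the two centers it contains. By \eqref{eq:monodromy},
$$(e-1)\vu=\varepsilon d\vx+\varepsilon'd\vy\quad\text{in }\ZZ/a\times\ZZ/b .$$
So $d$ divides $e-1$. As $0\leq e\leq d$ and $d\geq2$, we get $e=1$. Then $\varepsilon d\vx=\varepsilon'd\vy=0$, so the disc contains no cone point of order larger than one. A closed geodesic cannot lie in a once-punctured disc, so the second loop runs outside this disc. Thus both lobes of $\bar\gamma_j$ are once-punctured discs, as claimed.

\underline{Step 2.} \emph{Up to isotopy the $b_j$ form an embedded $d$-gon through all punctures.} They are pairwise non-isotopic, since the $\gamma_v$ are distinct. For $(a,b)=(3,3)$ there are only three arcs in $O$, and we are done. In all other cases $O$ has at least four punctures and cone points in total.

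Let $c_j$ be the boundary of a thin disc around $b_j$. It is obtained by smoothing the double point of $\bar\gamma_j$. Suppose $j\neq l$, and let $b_j$ and $b_l$ have $e$ common ends. The bigon criterion \cite{FM}, applied in the complement of the cone points, gives
$$4\,i(b_j,b_l)+2e=i(c_j,c_l)\leq\#(\bar\gamma_j\cap\bar\gamma_l),$$
where $i(b_j,b_l)$ counts interior intersections and the last term is counted with multiplicity. By \eqref{eq:pattern} the last term is the number of elements of $\mathcal N$ of class $l-j$.

For $d=2$ this number is $4$ and $e=2$, so the two arcs have disjoint interiors. For $d\geq3$ it is $2$ if $l=j\pm1$, and $0$ otherwise. So again all interiors can be made disjoint, and only consecutive arcs can share an end, and only one. Consecutive arcs do share an end, for otherwise their figure eights could be made disjoint, contrary to \eqref{eq:pattern}. Since there are exactly $d$ punctures, the claim follows.

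\underline{Step 3.} \emph{If $a,b>d$, the polygon separates the two cone points.} Assume it does not, so that one of its sides is an empty $d$-gon. Multiplying $\Phi$ by an element of $G$, we may assume $b_j=a_j$ for $1\leq j\leq d-1$. Then $b_0$ is the image of $a_{d-1}$ under a word in $\sigma_1^{\pm1},\dots,\sigma_{d-2}^{\pm1}$.

Let $\mathcal S$ be the thick subcategory generated by the $k(w)$ with $w\notin H$. By \eqref{eq:Tk} it is stable under $T_j^{\pm1}$ for $j\neq0$. So Propositions~\ref{prop:small} and~\ref{prop:half} show that all $\Phi k(v)$ lie in $\mathcal S$, whence $\mathcal S=\Tt$.

On the other hand, consider $N=P/(x^d,y^d)$. Its Koszul matrix factorization, given by $f=x^d\cdot x^{a-d}+y^d\cdot y^{b-d}$, is minimal, and the degrees of its generators lie in $H$. So $N\neq0$ in $\Tt$, but $h(N,k(w))=0$ for all $w\notin H$. This is a contradiction.

\underline{Step 4.} By Steps 2 and 3, an element of $\Mod(O)$ carries the polygon $\bigcup b_j$ to $\bigcup a_j$. After multiplying $\Phi$ by an element of $G$, each $\gamma_v$ is therefore one of the $\alpha_w$. By Proposition~\ref{prop:small} each $\Phi k(v)$ is a shift of some $k(w)$. Lemma~\ref{lem:standard} finishes the proof.
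\end{proof}

\begin{lemma}\label{lem:alexander}
A mapping class of $F$ which fixes every $\alpha_v$ is trivial.
\end{lemma}
\begin{proof}
The figure eights of the $a_j$ cut $O$ into discs, each with at most one puncture or cone point. Hence the $\alpha_v$ fill $F$. So the mapping class has finite order, and it is an isometry for some hyperbolic metric \cite{FM}. This isometry preserves each geodesic $\alpha_v$ and fixes its intersection point with $\alpha_{v+w}$ for every $w\in\mathcal N$.

If the isometry is not the identity, it acts on $\alpha_v$ as a reflection, with two fixed points. Then three of the six curves $\alpha_{v+w}$ have a common point. Two of the three indices $w$ lie in the same one of the sets $\pm\{\vx,\vy,-\vu\}$. But none of $\vx-\vy$, $2\vx+\vy$, $\vx+2\vy$ belongs to $\mathcal N$. So these two curves are disjoint, a contradiction.
\end{proof}

\subsection{Proofs of Theorems A and B}

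\begin{proof}[Proof of Theorem A]
The case $d=1$ is Corollary~\ref{cor:coprime}, so let $d\geq2$.

Assume first $n=2$. By Theorem~\ref{thm:generation} each $\Phi$ has a representative. By Lemma~\ref{lem:alexander} it is unique up to isotopy. Isotopic homeomorphisms of $F$ which commute with $C$ induce the same element of $\Mod(O)$, by the theorem of Birman and Hilden \cite{BH}. So we get a homomorphism $\Aut\Tt\to\Mod(O)$. It is surjective by Section~\ref{sect:twists}, and its kernel contains $\Zz$. If $\Phi$ is in the kernel, it is represented by some $w\in C$. Then $\Phi k(v)$ is a shift of $k(v+w)$ for all $v$, and $\Phi\in\Zz$ by Lemma~\ref{lem:rigid}.

For $n>2$ we apply Proposition~\ref{prop:reduction} with $r=2$. Standard automorphisms extend to $\Tt$, and so do the $T_j$ by \eqref{eq:extend}. Hence $G_2\to\Aut\Tt_2$ is bijective. Moreover $H\cap\LL_2=\ZZ\vc+\ZZ\vu$. So $\Aut\Tt/\Zz\cong G_2/(\Zz\cap G_2)\cong\Mod(O)$.
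\end{proof}

\begin{proof}[Proof of Theorem B]
The group generated by $\Aut(\coh\XX)$ and the suspension is generated by twists, permutations of equal weights and the suspension \cite{LM}. It is virtually abelian, so (i) implies (ii).

If (iii) fails, there are two weights $a,b\geq3$ with $d\geq2$ and $(a,b)\neq(3,3)$. Then $O_{a,b}$ has at least four punctures and cone points in total, so $\Mod(O_{a,b})$ contains a free group of rank two. By Theorem~\ref{thm:generation} and \eqref{eq:extend}, the stabilizer of $\iota\Tt(a,b)$ in $\Aut(\svect\XX)$ maps onto $\Mod(O_{a,b})$. So (ii) fails.

Assume (iii). Since $\chi_\XX<0$, either the weights larger than $2$ are pairwise coprime, or the type is $(3,3,c)$ with $c\geq4$ prime to $3$. In the first case the automorphism group is $\Zz$. In the second case its quotient by $\Zz$ is the symmetric group on three letters, generated by the twist $(\vx_1)$ and the transposition. In both cases (i) holds.
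\end{proof}

\begin{corollary}\label{cor:K0}
Let $a,b$ be odd with $\gcd(a,b)>1$ and $(a,b)\neq(3,3)$, and let $c\geq2$. Then $\svect\XX(a,b,c)$ contains two exceptional objects with the same class in the Grothendieck group which are not shifts of each other.
\end{corollary}
\begin{proof}
As $\iota$ is fully faithful, it suffices to treat $\Tt(a,b)$. Let $t$ and $s$ be the actions of $T_0$ and $(-\vu)$ on $\mathrm K_0(\Tt)$, and let $V$ be spanned by the classes of the $k(v)$ with $v\in H$. By \eqref{eq:Tk}, the image of $t-1$ lies in $V$, and $t=-s$ on $V$. Further $s^m=1$ and $m$ is odd. Hence
$$t^{2m}-1=\sum_{l=0}^{2m-1}(-s)^l\,(t-1)=0 .$$
But $\sigma_0$ has infinite order, so $T_0^{2m}\notin\Zz$. By Lemma~\ref{lem:rigid}, some $T_0^{2m}k(v)$ is not a shift of $k(v)$.
\end{proof}

\section{The link to cluster algebras}\label{sect:cluster}

Let $k=\mathbb C$, $a,b\geq3$, $N=a+b$ and $\Tt=\Tt(a,b)$. We consider the cluster variables of $\Gr(a,N)$ up to frozen factors. The \define{cluster modular group} $\Gg$ consists of the permutations of the mutable cluster variables which send clusters to clusters and preserve the mutable quivers.

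\subsection{The Grassmannian cluster category}
We have $\LL/\ZZ\vu=\ZZ/N$. The $\ZZ/N$-graded Cohen--Macaulay modules over the completion of $S$ form the category of Jensen, King and Su \cite{JKS}. Let $\Cc$ be its stable category. We recall the following facts.
\begin{enumerate}
\item[(1)] Coarsening the grading gives a covering functor $\pi:\Tt\to\Cc$ with group generated by $(-\vu)=\Se[-2]$. It identifies $\Cc$ with the generalized cluster category of the rectangle $\Sigma$. The ideals $(x^i,y^j)$, $0<i<a$, $0<j<b$, form a tilting object $U$ with endomorphism algebra $\Sigma$, and $\pi U$ is the cluster-tilting object of the rectangular seed \cite{JKS,DL,HIMO}.
\item[(2)] The cluster-tilting objects \define{reachable} from $\pi U$ by mutations correspond bijectively to the clusters, and their indecomposable summands to the mutable cluster variables \cite{JKS,CKLP}. Their mutations lift to mutations of $(\vu)$-stable cluster-tilting subcategories of $\Tt$ \cite{AO}.
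\item[(3)] The modules $M_J$ of rank one are indexed by the $a$-element subsets $J\subset\ZZ/N$, and correspond to the Pl\"ucker coordinates $\Delta_J$. The projective module generated in degree $l$ is $M_{[l+1,l+a]}$. If $l\notin J$ and $l+1\in J$, replacing $l+1$ by $l$ gives a submodule of $M_J$ whose quotient is simple of degree $l$ \cite{JKS}. Cluster-tilting objects consisting of modules of rank one are reachable \cite{JKS,OhPS}.
\end{enumerate}

Let $G^{\mathrm r}$ be the set of $\Phi\in\Aut\Tt$ such that $\pi\Phi U$ is reachable. By (2) it is a subgroup, and it comes with a homomorphism $G^{\mathrm r}\to\Gg$.

\begin{proposition}\label{prop:lift}
The homomorphism $G^{\mathrm r}\to\Gg$ is surjective, and its kernel is generated by $(\vu)$.
\end{proposition}
\begin{proof}
The graded algebra $\bigoplus_l\Hom(U,U(l\vu))$ is the Jacobian algebra of a graded quiver with potential $(Q,\mathsf w)$. Here $Q$ is the rectangular grid, with arrows of degree $0$, together with one backward diagonal of degree $1$ in each square. The potential $\mathsf w$ is a signed sum of all triangles, and it is rigid \cite{BIRSm}.

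Let $g\in\Gg$. Lift a mutation sequence from the initial cluster to its image under $g$, and call the resulting object $U'\in\Tt$. By \cite[Section~6]{AO} the graded endomorphism algebra of $U'$ is the Jacobian algebra of the mutated graded quiver with potential. Its quiver is identified with $Q$ by $g$. Its potential $\mathsf w'$ is rigid \cite{DWZ}, and it is homogeneous of degree one for some grading of the arrows.

Rigidity passes to full subquivers \cite{DWZ}, so each triangle occurs in $\mathsf w'$ and has degree one. The triangles fill a disc. Hence the two gradings of $Q$ differ by a coboundary, and they agree after twisting the summands of $U'$ by multiples of $\vu$. Now the only cycles of degree one are the triangles. As they fill a disc, a rescaling of the arrows turns $\mathsf w'$ into $\mathsf w$.

So the cluster-tilting subcategories generated by $U$ and $U'$ are equivalent, compatibly with $\Se[-2]$ and with the labelling given by $g$. The recognition theorem \cite[Section~3]{AO} extends such an equivalence to an exact self-equivalence of $\Tt$. This is a preimage of $g$.

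If $\Phi$ is in the kernel, it twists each summand of $U$ by a multiple of $\vu$. It preserves the degrees of the arrows of $Q$, so all these multiples agree. After removing this twist, $\Phi$ fixes the indecomposable projective $\Sigma$-modules, hence the simple ones. It is then trivial by the proof of Lemma~\ref{lem:rigid}.
\end{proof}

\subsection{Braid symmetries}
Let $d\geq2$ and $1\leq j<d$. Call $(l,l+1)$ a \define{block} if $l\equiv j$ modulo $d$, and let $s$ be the permutation of $\ZZ/N$ which interchanges the two members of each block. Fraser's symmetry $\mathsf f_j$ acts on configurations of $N$ vectors. It replaces each block $(v_l,v_{l+1})$ by a pair $(v_{l+1},w_l)$ with $v_{l+1}\wedge w_l=v_l\wedge v_{l+1}$, and it defines an element of $\Gg$ \cite[Section~5]{Fraser}. Consequently, up to signs and frozen factors,
\begin{equation}\label{eq:fraser}
\mathsf f_j^*\Delta_J=\Delta_{sJ}\quad\text{if $J$ meets no block in its second member alone.}
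\end{equation}

\begin{proof}[Proof of Theorem C]
A standard automorphism sends $U$ to an object whose summands have rank one, because the syzygy of a two-generated module of rank one has rank one. By (3) it lies in $G^{\mathrm r}$.

Let $d\geq2$, and let $\Phi\in G^{\mathrm r}$ be a preimage of $\mathsf f_j^*$. Let $T$ be the functor $T_{-j}$, which belongs to the simple modules whose degree is $j$ modulo $d$. We claim that $\Phi T$ is standard. Let $k_l=k(v)$ be a simple module whose degree is $l$ modulo $N$. By (3),
$$\pi k_l[-1]=M_{J_l},\qquad J_l=\{l\}\cup[l+2,l+a].$$

If $l\not\equiv j$ modulo $d$, then \eqref{eq:Tk} and (3) give $\pi Tk_l[-1]=M_{sJ_l}$. The set $sJ_l$ satisfies the condition in \eqref{eq:fraser}. Hence $\pi\Phi Tk_l=\pi k_l$.

If $l\equiv j$ modulo $d$, then $\pi Tk_l=\pi k_l[1]$, and $J_l$ itself satisfies the condition in \eqref{eq:fraser}. So $\Phi$ sends $M_{J_l}$ to $M_{sJ_l}$, where $sJ_l=[l+1,l+a-1]\cup\{l+a+1\}$. By (3) this module has a projective submodule with simple quotient.

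In both cases $\Phi Tk(v)$ is a shift of some $k(w)$, and the claim follows from Lemma~\ref{lem:standard}. Hence $T\in G^{\mathrm r}$. The other twist functors are conjugate to $T$ under $(\vx)$. So Theorem~\ref{thm:generation}, or Corollary~\ref{cor:coprime} if $d=1$, gives $G^{\mathrm r}=\Aut\Tt$. By Proposition~\ref{prop:lift},
$$\Gg\cong\Aut\Tt/\langle(\vu)\rangle ,$$
and $\Gg$ is generated by the $\mathsf f_j$ and the standard automorphisms. The latter induce the cyclic shift, the twist and the transposition.

Finally, $\Zz/\langle(\vu)\rangle$ is generated by the suspension. No odd suspension is a twist, by Proposition~\ref{prop:known}(iii), and $\vc$ has order $N/d$ in $\LL/\ZZ\vu$. So this group has order $2N/d$, and Theorem~A gives the exact sequence.
\end{proof}

\section{Comments and Problems}\label{sect:comments}

\subsection{The remaining weight triples}
Suppose all three weights exceed $2$ and at least two pairs of them have a common divisor. For $\chi_\XX<0$, Theorem~B shows that there are nonstandard automorphisms, but we have not determined the group. The method stops because only $x_1x_2x_3$, and no smaller squarefree monomial, has its degree in $H$. The zero locus is then no longer described by a gentle algebra.

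Theorem~A suggests an answer. The punctures of $O$ may be viewed as the roots of a polynomial $\prod_{i=1}^d(x^{a/d}-t_iy^{b/d})$, and $\Mod(O)$ as the fundamental group of the moduli of such polynomials. In general one may ask whether $\Aut\Tt/\Zz$ is the orbifold fundamental group of the moduli space of weighted homogeneous isolated singularities with the given weights. For type $(d,d,d)$ this is the moduli space of smooth plane curves of degree $d$.

\subsection{Exceptional sequences and cluster-tilting objects}
We have not decided whether the braid group acts transitively on the full exceptional sequences of $\svect\XX$ for $\chi_\XX<0$. For other categories transitivity can fail \cite{CHS,Nord}. Similarly, Section~\ref{sect:cluster} shows that every automorphism of $\Tt(a,b)$ preserves reachability. It does not show that every cluster-tilting object of $\Cc$ is reachable.

\end{document}
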